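# Free field limits of stable random surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gradient random surfaces in two or more dimensions are expected to resemble the Gaussian free field on large scales. This is known for uniformly convex potentials and for several non-convex families with rapidly decaying edge weights. We prove it for every bounded, integrable weight that is a mixture of centred Gaussians, with no ellipticity or moment assumption on the mixture. The result holds for zero boundary values and for all tempered ergodic Gibbs measures of zero tilt.

This class contains every symmetric stable density. For such weights we also show that the tilt must vanish, so that all tempered ergodic Gibbs measures have free field limits.

## 1. Introduction

Our subject is the random function $\phi:\mathbb Z^d\to\mathbb R$ which vanishes off a finite set $\Lambda$ and has law
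$$P_\Lambda(d\phi)\ \propto\ \prod_{e}w(\nabla_e\phi)\prod_{x\in\Lambda}d\phi(x).\tag{1.1}$$
The first product is over the nearest neighbour edges meeting $\Lambda$, and the weight $w=e^{-V}$ is even and integrable.

When $d=1$ this is a random walk bridge, and a stable weight produces a stable scaling limit. When $d\ge2$ the limit is expected to be the Gaussian free field for a very wide class of weights. Proving this for non-convex $V$ is a long-standing problem, for which [14] is a good introduction.

The uniformly convex case was settled by Naddaf and Spencer [12] and by Giacomin, Olla and Spohn [9]. Perturbations of it are treated in [8], and non-convex potentials with at least quadratic growth in [7]. The work closest to ours concerns mixtures of Gaussians, which can have phase transitions [3]. Biskup and Spohn [4] obtained the free field limit at zero tilt when the variances being mixed are bounded away from zero and infinity. Beyond that assumption progress has been made one family at a time. Ye [15], building on Brydges and Spencer [5], treated potentials such as $(1+t^2)^\gamma$ for $d\ge3$, and Armstrong and Wu [2] treated $V(t)=|t|$. For polynomially decaying weights Sellke [13] proved localisation and moment bounds. As far as we know, no scaling limit has been established for any stable weight other than the Gaussian.

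We follow the method that Adler, Samorodnitsky and Taylor [1] used for excursion sets of stable fields. One conditions on the variables that make the field Gaussian, applies a Gaussian theorem, and averages. The averaging is delicate, since the conditioning variables have few moments. What then distinguishes the heavy-tailed case is the effect of a single large jump.

We have two goals. The first is to remove both of the Biskup–Spohn bounds, for all bounded weights at once. The second is to see what heavy tails do change: a surface can tear along one large jump, and this prevents it from carrying a tilt. We make no claim about weights that are not Gaussian mixtures, or about non-zero tilts when $V$ grows at least linearly.

Section 2 contains the definitions, and Section 3 states the Gaussian theorem that we need. The main results are in Sections 4 and 5, for zero boundary values and for Gibbs measures respectively. Section 6 passes from gradients to heights, and an appendix proves the Gaussian theorem.

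## 2. Gaussian mixtures and the free field

Throughout, $d\ge2$ and
$$w(t)=e^{-V(t)}=\int_0^\infty e^{-\kappa t^2/2}\rho(d\kappa),\qquad \int_0^\infty\kappa^{-1/2}\rho(d\kappa)<\infty,\tag{2.1}$$
where $\rho$ is a probability measure on $(0,\infty)$. Up to a constant factor, these are all the bounded, integrable mixtures of centred Gaussians.

A symmetric $\alpha$-stable variable has the form $X^{1/2}G$, with $G$ normal and $X>0$ independent of $G$. Its density is bounded, and so is of this type for every $\alpha\in(0,2]$. Other examples are $(1+t^2)^{-\beta}$ with $\beta>1/2$, and $e^{-\beta|t|^p}$ with $\beta>0$ and $0<p\le2$.

Laplace transforms are log-convex, so $s\mapsto V(\sqrt s)$ is concave. It is also increasing and vanishes at zero, and is therefore subadditive. This gives
$$V(s+t)+V(s-t)\le 2V(s)+2V(t),\qquad V(t)\le C(1+t^2).\tag{2.2}$$

Let $B$ be the set of edges $e=(x,x+e_i)$, let $B(\Lambda)$ consist of those meeting $\Lambda$, and put $\nabla_eu=u(x+e_i)-u(x)$. Lattice shifts are denoted by $\tau_x$.

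The set $D$ will be either a bounded Lipschitz domain or $\mathbb R^d$, and $D_N=\{x\in\mathbb Z^d:x/N\in D\}$. For $J\in C_c(\mathbb R^d;\mathbb R^d)$ write $J_e=J_i(x/N)$ when $e=(x,x+e_i)$, and set
$$X_N(J)=N^{-d/2}\sum_eJ_e\nabla_e\phi .$$
For a positive definite matrix $A$, define
$$q_{A,D}(J)=\sup_{g\in C_c^\infty(D)}\Big\{2\int J\cdot\nabla g-\int\nabla g\cdot A\nabla g\Big\}.$$
This is the variance of $\int J\cdot\nabla\Phi$ when $\Phi$ is the Gaussian free field on $D$ with covariance $(-\operatorname{div}A\nabla)^{-1}$.

We say that a surface *converges to the free field on $D$ with stiffness $A$* if, for every $J$,
$$X_N(J)\Rightarrow\mathcal N(0,q_{A,D}(J))\quad\text{and}\quad \mathbb E X_N(J)^2\to q_{A,D}(J).$$
Joint convergence for several $J$ follows by linearity.

## 3. Gaussian surfaces with random conductances

For conductances $\kappa\in\Omega=(0,\infty)^B$, put $\mathcal E(u)=\sum_e\kappa_e(\nabla_eu)^2$. Under the Gaussian density proportional to $e^{-\mathcal E/2}$ on functions vanishing off $\Lambda$, a finite sum $\sum_e j_e\nabla_e\phi$ has variance
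$$\sup_u\Big\{2\sum_ej_e\nabla_eu-\mathcal E(u)\Big\},\tag{3.1}$$
where $u$ vanishes off $\Lambda$. For $\Lambda=\mathbb Z^d$ we take (3.1), with finitely supported $u$, as the definition of the centred Gaussian gradient field. After rescaling $u$, the variance of $X_N(J)$ on $D_N$ is
$$W_N(J)=\sup_v\Big\{2N^{1-d}\sum_eJ_e\nabla_ev-N^{2-d}\mathcal E(v)\Big\},\tag{3.2}$$
where $v$ has finite support in $D_N$.

The usual treatments of (3.2) assume moments of both $\kappa_e$ and $1/\kappa_e$. We shall assume neither.

For $e=(x,x+e_i)$, let $\theta_e$ be the graph formed by the two unit squares which contain $e$ and are parallel to $e_{i+1}$, with indices taken modulo $d$. It consists of three edge-disjoint paths, of lengths $1,3,3$, between the ends of $e$. Let
$$r_e=\sup_u\frac{(\nabla_eu)^2}{\sum_{f\in\theta_e}\kappa_f(\nabla_fu)^2}$$
be its effective resistance. This is decreasing in $\kappa$. Each edge belongs to seven of the graphs $\theta_e$, so $\sum_e(\nabla_eu)^2/r_e\le7\mathcal E(u)$, and hence
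$$\Big(\sum_e|j_e\nabla_eu|\Big)^2\le7\,\mathcal E(u)\sum_er_ej_e^2 .\tag{3.3}$$

Thus (3.1) is at most $7\sum r_ej_e^2$. We may first replace $j$ by its orthogonal projection onto the closed span of the admissible gradients. The squared norm of that projection is the value of (3.1) at $\kappa\equiv1$. For random $\kappa$ we obtain
$$\mathbb E\,[\text{variance (3.1)}]\le 7\sup_e\mathbb E r_e\times[\text{variance (3.1) at }\kappa\equiv1].\tag{3.4}$$

We write $\preceq$ for stochastic order on $\Omega$.

**Theorem 3.1.** *Let $\nu$ be a stationary ergodic law on $\Omega$ such that $\nu\preceq\rho^{\otimes B}$ and every $r_e$ is $\nu$-integrable. Then there is a positive definite matrix $A=A(\nu)$ with the following property.*

*Let the laws $\nu_N$ satisfy $\nu\preceq\nu_N\preceq\rho^{\otimes B}$. Suppose that, for every closed cube $U\subset D$, the empirical measure of $\{\tau_x\kappa:x/N\in U\}$ converges weakly to $\nu$ in $\nu_N$-probability. Then, for every $J\in C_c(\mathbb R^d;\mathbb R^d)$,*
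$$\mathbb E_{\nu_N}\big|W_N(J)-q_{A,D}(J)\big|\to0.$$
*If $\nu$ is invariant under all lattice symmetries, then $A$ is a multiple of the identity.*

The choice $\nu_N=\nu$ is allowed, by the ergodic theorem.

Now suppose that a surface is centred Gaussian given $\kappa$, with variances (3.1). Then
$$\mathbb E e^{itX_N(J)}=\mathbb E e^{-t^2W_N(J)/2},\qquad \mathbb E X_N(J)^2=\mathbb E W_N(J).\tag{3.5}$$
It therefore converges to the free field whenever Theorem 3.1 applies. The proof of that theorem is deferred to the appendix.

## 4. Surfaces with zero boundary values

**Theorem 4.1.** *Let $d\ge2$ and let $w$ satisfy (2.1). There is a constant $a=a(w,d)\in(0,\infty)$ such that, for every bounded Lipschitz domain $D$, the surface with law $P_{D_N}$ converges to the free field on $D$ with stiffness $aI$.*

It is worth seeing why a stable weight should give a Gaussian limit. In one dimension a large increment stretches one edge. In $d$ dimensions, lifting even one site stretches $2d$ edges. For an $\alpha$-stable weight with $\alpha<2$, the density of a height given its neighbours therefore decays like $|t|^{-2d(1+\alpha)}$. High moments remain infinite, which rules out arguments based on Laplace transforms. The second moment, however, survives for every $\alpha$, and we shall see that three edge-disjoint paths are enough to guarantee it.

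Monotonicity of the conductances, which we use below, appears in Buchholz [6] and Sellke [13]. The use of disjoint paths to gain moments is also in [13].

**Proof of Theorem 4.1.** Insert (2.1) into (1.1), with one variable $\kappa_e$ for each edge, as in [3, 4]. Given $\kappa$, the surface is the Gaussian one of Section 3. The law of $\kappa$ is
$$\nu_\Lambda(d\kappa)\ \propto\ (\det L^\Lambda_\kappa)^{-1/2}\rho^{\otimes B}(d\kappa),\tag{4.1}$$
where $L^\Lambda_\kappa$ is the matrix of $\mathcal E$ on functions vanishing off $\Lambda$. The normalising constant is finite because $w$ is bounded and integrable.

Differentiation gives
$$\partial_{\kappa_e}\log\det L^\Lambda_\kappa=\big\langle\nabla_e,(L^\Lambda_\kappa)^{-1}\nabla_e\big\rangle=\sup_{\operatorname{supp}u\subset\Lambda}\frac{(\nabla_eu)^2}{\mathcal E(u)}.\tag{4.2}$$
This is decreasing in every conductance. Hence the density in (4.1) is log-supermodular, and $\nu_\Lambda$ satisfies the FKG inequality: increasing functions are positively correlated [11].

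The right side of (4.2) also increases with $\Lambda$. For $\Lambda'\subset\Lambda$ the density $d\nu_\Lambda/d\nu_{\Lambda'}$ is therefore decreasing, and FKG gives
$$\nu_\Lambda\preceq\nu_{\Lambda'}\preceq\nu_\emptyset=\rho^{\otimes B}.\tag{4.3}$$
Consequently $\nu_\Lambda$ decreases, as $\Lambda\uparrow\mathbb Z^d$, to a law $\nu$ on $[0,\infty)^B$. The limit does not depend on the exhausting sequence, so it is invariant under shifts and lattice symmetries.

Suppose that $\theta=\theta_e$ lies inside $\Lambda$, and condition on the conductances off $\theta$. Integrating out all the heights except for the gradients on $\theta$ shows that the conductances on $\theta$ have a law of the form (4.4) below. By Lemma 4.2 this law dominates a fixed law on $(0,\infty)^\theta$ under which $r_e$ is integrable. The domination passes to the limit. Thus $\nu$ lives on $\Omega$, and $r_e$ is $\nu$-integrable.

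Lemma 4.3 supplies the remaining hypotheses of Theorem 3.1, with $\nu_N=\nu_{D_N}$. The result follows from (3.5). $\square$

For the first lemma, let $L^\theta_\kappa$ be the matrix of $\sum_{f\in\theta}\kappa_f(\nabla_fu)^2$ on the five-dimensional space of functions on the vertices of $\theta$ modulo constants.

**Lemma 4.2.** *For a non-negative definite matrix $S$ on this space, let*
$$\pi_S(d\kappa)\ \propto\ \det(S+L^\theta_\kappa)^{-1/2}\rho^{\otimes\theta}(d\kappa).\tag{4.4}$$
*Then $\pi_0\preceq\pi_S$, and $\int r_e\,d\pi_0<\infty$.*

*Proof.* The analogue of (4.2) shows that $\pi_0$ satisfies FKG, and that
$$\partial_{\kappa_f}\log\det(S+L^\theta_\kappa)\le\partial_{\kappa_f}\log\det L^\theta_\kappa .$$
So $d\pi_S/d\pi_0$ is increasing, which proves the first claim.

Next, $\pi_0$ is the law of the conductances of the surface with weight $w$ on the graph $\theta$ alone, and $r_e$ is the conditional variance of $\nabla_e\phi$ for that surface. Integrating over the four interior vertices of the two long paths gives
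$$\int r_e\,d\pi_0=\frac{\int t^2\,w(t)\,w^{*3}(t)^2\,dt}{\int w(t)\,w^{*3}(t)^2\,dt}.$$
The convolution $w^{*3}$ is an integrable mixture of centred Gaussians. It is therefore decreasing in $|t|$, and so $|t|\,w^{*3}(t)$ is bounded. The numerator is at most $C\int w<\infty$. $\square$

**Lemma 4.3.** *The law $\nu$ is ergodic. For every closed cube $U\subset D$, the empirical measure of $\{\tau_x\kappa:x/N\in U\}$ converges weakly to $\nu$ in $\nu_{D_N}$-probability.*

*Proof.* Let $h$ be a monomial in finitely many of the variables $\kappa_e/(1+\kappa_e)$. Let $\bar h_N$ be the average of $h(\tau_x\kappa)$ over $x/N\in U$. Both functions are increasing and take values in $[0,1]$.

Given $\varepsilon>0$, choose a cube $\Lambda_0$ with $\nu_{\Lambda_0}(h)\le\nu(h)+\varepsilon$. Take a periodic array of cubes of side $L$, separated by corridors one site wide, and let $\Lambda'$ be the union of those that meet $NU$. For large $N$ we have $\Lambda'\subset D_N$.

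The determinant in (4.1) factorises over the cubes, so the variance of $\bar h_N$ under $\nu_{\Lambda'}$ tends to zero. By (4.3), $\nu_{\Lambda'}(h\circ\tau_x)\le\nu(h)+\varepsilon$ whenever $x+\Lambda_0\subset\Lambda'$. For large fixed $L$, the mean of $\bar h_N$ under $\nu_{\Lambda'}$ is thus eventually at most $\nu(h)+2\varepsilon$.

Both $\nu_{D_N}$ and $\nu$ are dominated by $\nu_{\Lambda'}$. Under either law, therefore, $(\bar h_N-\nu(h))_+\to0$ in $L^1$. Under either law the mean of $\bar h_N$ is at least $\nu(h)$. It follows that $\bar h_N\to\nu(h)$ in $L^1$.

In the coordinates $\kappa_e/(1+\kappa_e)$, the monomials span a dense subspace of $C([0,1]^B)$. This proves convergence of the empirical measures. They also span a dense subspace of $L^1(\nu)$, which proves ergodicity. $\square$

## 5. Gibbs measures

In infinite volume we consider the gradients $\eta_e=\nabla_e\phi$, which determine $\phi$ up to a constant. Since $d\ge2$, the complement of a cube $\Lambda$ is connected. The $\sigma$-field $\mathcal F_\Lambda=\sigma(\eta_e:e\notin B(\Lambda))$ therefore determines $\phi$ off $\Lambda$ up to a constant.

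A law $\mu$ for $\eta$ is a *gradient Gibbs measure* if, for every cube $\Lambda$, the heights in $\Lambda$ have conditional density proportional to $\prod_{e\in B(\Lambda)}w(\nabla_e\phi)$ given $\mathcal F_\Lambda$. A stationary $\mu$ is *tempered* if $\mathbb E\eta_e^2<\infty$ for all $e$. Its *tilt* is the vector $(\mathbb E\eta_{(0,e_i)})_{i\le d}$.

**Theorem 5.1.** *Let $d\ge2$, let $w$ satisfy (2.1), and let $\mu$ be a tempered, stationary, ergodic gradient Gibbs measure.*

(a) *If $\mu$ has zero tilt, it converges to the free field on $\mathbb R^d$ with some positive definite stiffness $A(\mu)$.*

(b) *If $V(t)=o(t)$ as $t\to\infty$, then $\mu$ has zero tilt, and so (a) applies. This is the case for every symmetric $\alpha$-stable weight with $\alpha<2$.*

Measures as in (a) always exist. By (3.3) and Section 4, the bound $\mathbb E(\sum j_e\eta_e)^2\le C\sum j_e^2$ holds under every $P_\Lambda$. Shift averages of these laws over growing cubes are therefore tight. Any limit is stationary and obeys the same bound. It is Gibbs because the conditional densities depend continuously on the boundary values. The bound forces almost every ergodic component to be tempered and to have zero tilt.

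The reason for (b) is the large jump mentioned in the introduction. A tilt spread over a cube of side $L$ costs energy of order $L^d$. The surface can instead lie flat and tear along the boundary of the cube, at a cost of about $L^{d-1}V(L)=o(L^d)$. The proof turns this comparison into a bound on the conditional mean of the surface, and the same bound serves for (a).

**Proof of Theorem 5.1.** Given $\eta$, choose the $\kappa_e$ independently, with laws
$$e^{-\kappa\eta_e^2/2}\rho(d\kappa)/w(\eta_e).\tag{5.1}$$
Each of these is dominated by $\rho$. The law $\nu$ of $\kappa$ is a factor of the product of $\mu$ with an i.i.d. field. Hence $\nu$ is stationary and ergodic, and $\nu\preceq\rho^{\otimes B}$.

Let $\mathcal G_\Lambda=\mathcal F_\Lambda\vee\sigma(\kappa)$. Given $\mathcal G_\Lambda$, the surface is the sum of two terms. One is the centred Gaussian surface on $\Lambda$. The other is the function $h^\Lambda$ which agrees with $\phi$ off $\Lambda$ and minimises the energy over $B(\Lambda)$. In particular $\nabla_eh^\Lambda=\mathbb E(\eta_e\mid\mathcal G_\Lambda)$. Put
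$$H_\Lambda=\sum_{e\in B(\Lambda)}\kappa_e(\nabla_eh^\Lambda)^2,\qquad \Lambda_L=[-L,L]^d\cap\mathbb Z^d .$$
Lemma 5.2 below shows that $\mathbb EH_{\Lambda_L}=o(L^d)$ under the hypothesis of either (a) or (b).

By Jensen's inequality, $\mathbb E\kappa_e(\nabla_eh^\Lambda)^2$ decreases as $\Lambda$ grows. Together with stationarity this gives, for fixed $e$ and large $L$,
$$\mathbb E\kappa_e(\nabla_eh^{\Lambda_{3L}})^2\le CL^{-d}\,\mathbb EH_{\Lambda_L}\to0 .$$
So $\nabla_eh^{\Lambda_L}\to0$ in probability. Passing to the limit in conditional characteristic functions, we find that $\eta$, given $\kappa$, is the centred Gaussian gradient field of Section 3. Its tilt is therefore zero, which proves (b).

To finish (a) we need only show that $r_e$ is integrable. Let $\theta=\theta_e$, condition on the conductances off $\theta$, and let $\pi$ be the conditional law of those on $\theta$.

By (3.1), given $\kappa$, the vector $\eta_\theta$ is Gaussian with inverse covariance $S+L^\theta_\kappa$. Here $\langle\eta_\theta,S\eta_\theta\rangle$ is the infimum of $\sum_{f\notin\theta}\kappa_f(\nabla_fu)^2$ over finitely supported $u$ with gradient $\eta_\theta$ on $\theta$. In particular $S$ does not depend on $\kappa_\theta$. By Bayes' formula, conditioning further on $\eta_\theta$ gives $\kappa_\theta$ a law proportional to
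$$\det(S+L^\theta_\kappa)^{1/2}\exp\Big(-\tfrac12\sum_{f\in\theta}\kappa_f\eta_f^2\Big)\,\pi(d\kappa).$$
This must agree with the product of the laws (5.1). Hence $\pi=\pi_S$, and Lemma 4.2 gives $\mathbb Er_e<\infty$. Theorem 3.1, with $\nu_N=\nu$, and (3.5) complete the proof. $\square$

**Lemma 5.2.** *If $\mu$ has zero tilt, or if $V(t)=o(t)$, then $\mathbb EH_{\Lambda_L}=o(L^d)$.*

*Proof.* Write $\Lambda=\Lambda_L$ and normalise $\phi(0)=0$. Integrating out the heights shows that, given $\mathcal F_\Lambda$, the conductances on $B(\Lambda)$ have law $Z^{-1}e^{-H_\Lambda/2}\nu_\Lambda(d\kappa)$. Here $Z$ is the ratio of the partition function with the given boundary values to the one with zero boundary values. Thus $\mathbb E(e^{H_\Lambda/2}\mid\mathcal F_\Lambda)=1/Z$.

Let $\psi$ be any function agreeing with $\phi$ off $\Lambda$. A change of variables gives
$$Z=\int\exp\Big(-\sum_{e\in B(\Lambda)}\big[V(\nabla_eu+\nabla_e\psi)-V(\nabla_eu)\big]\Big)P_\Lambda(du).$$
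Average the integrand over $u$ and $-u$. The arithmetic–geometric mean inequality and (2.2) give $Z\ge\exp(-\sum_{B(\Lambda)}V(\nabla_e\psi))$. This holds for all such $\psi$ simultaneously, so $\psi$ may depend on the whole surface. By Jensen's inequality,
$$\mathbb EH_\Lambda\le2\,\mathbb E\sum_{e\in B(\Lambda)}V(\nabla_e\psi).\tag{5.2}$$

Suppose first that $V(t)=o(t)$, and take $\psi=0$ on $\Lambda$. Only the $O(L^{d-1})$ boundary edges contribute, and on each of them $\mathbb E|\nabla_e\psi|\le CL$. Since $V(t)\le C_\varepsilon+\varepsilon|t|$ for every $\varepsilon>0$, the right side of (5.2) is $o(L^d)$.

Suppose next that the tilt is zero. By the mean ergodic theorem, $\phi(ne_i)/n$ converges in $L^2$. Shifting the configuration by any $e_j$ changes this quantity by two gradients divided by $n$. The limit is therefore shift invariant, and so equals its mean, which is zero. Moving along one axis at a time, we obtain
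$$\max_{x\in\Lambda_{L+1}}\mathbb E\phi(x)^2=o(L^2).$$
Take $\psi=\zeta\phi$, where $0\le\zeta\le1$, $\zeta=1$ off $\Lambda$, $\zeta=0$ at distance more than $\delta L$ from $\Lambda^c$, and $|\nabla\zeta|\le C/(\delta L)$. Only $O(\delta L^d)$ edges contribute to (5.2). By the second inequality in (2.2), its right side is at most $C\delta L^d+\delta^{-2}o(L^d)$. Let $L\to\infty$ and then $\delta\to0$. $\square$

## 6. On the convergence of heights

In a bounded domain, Theorem 4.1 also gives convergence of the surface as a random distribution. Extend $\phi$ to $\mathbb R^d$ by multilinear interpolation, and set $\Phi_N(y)=N^{d/2-1}\phi(Ny)$.

**Corollary 6.1.** *In the setting of Theorem 4.1, $\Phi_N$ converges in law in $H^{-s}(\mathbb R^d)$, for every $s>d/2-1$, to the centred Gaussian field with covariance $a^{-1}(-\Delta_D)^{-1}$. Here $\Delta_D$ is the Dirichlet Laplacian.*

*Proof.* The $\Phi_N$ are supported in a fixed ball, and $\|\Phi_N\|_{H^1}^2\le C\sum_e(\nabla_e\phi)^2$. By (3.4), their Fourier transforms satisfy
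$$\mathbb E|\widehat\Phi_N(\xi)|^2\le C(1+|\xi|^2)^{-1}.$$
So $\mathbb E\|\Phi_N\|^2_{H^{-s'}}$ is bounded for every $s'>d/2-1$, and tightness follows from Rellich's theorem.

Given $f\in C_c^\infty(\mathbb R^d)$, choose $J\in C_c^\infty$ with $-\operatorname{div}J=f$ near $\overline D$. Summation by parts gives
$$\int f\Phi_N-X_N(J)=N^{-d/2-1}\sum_xc_x\phi(x),\qquad c_x=O(1/N).$$
By (3.4) and the discrete Poincaré inequality, this difference tends to zero in $L^2$. Finally, $q_{aI,D}(J)=a^{-1}\langle f,(-\Delta_D)^{-1}f\rangle$. $\square$

## 7. Appendix: On homogenisation without moments

We now prove Theorem 3.1. The argument is the method of oscillating test functions of Murat and Tartar; see [10]. Two modifications replace the usual moment conditions. Small conductances are controlled by (3.3), and clusters of large conductances are treated as rigid.

**Heavy clusters.** Fix $K$ with $\rho((K,\infty))\le1/(4d)$ which is not an atom of any one-edge marginal of $\nu$. Call $e$ *heavy* if $\kappa_e>K$. Let $\mathcal C(x)$ be the set of sites joined to $x$ by heavy edges, including $x$ itself, and let $b(x)\in\mathbb R^d$ be its barycentre.

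Under any law dominated by $\rho^{\otimes B}$, counting paths shows that $\mathcal C(x)$ reaches distance $n$ from $x$ with probability at most $2^{-n}$. Hence $\nabla_eb$ has uniformly bounded moments of every order. Also $\nabla_eb=0$ on heavy edges, so
$$\kappa_e|\nabla_eb|^2\le K|\nabla_eb|^2.\tag{7.1}$$
With probability tending to one, $\operatorname{diam}\mathcal C(x)\le(N+|x|)^{1/2}$ for all $x$. We work on this event.

**The matrix $A$.** Let $\mathcal H$ be the Hilbert space of stationary edge fields $\xi_{(x,x+e_i)}=\xi_i(\tau_x\kappa)$, with norm
$$\|\xi\|^2=\mathbb E_\nu\sum_i\kappa_{(0,e_i)}\xi_i^2 .$$
We identify a function $\chi$ on $\Omega$ with the field $\chi(\tau_x\kappa)$. Let $\mathcal P$ be the closure of those $\nabla\chi\in\mathcal H$ for which $\chi$ is bounded and measurable.

By (7.1), $\nabla b_k\in\mathcal H$ for each coordinate $k$. Let $\xi^k$ be its projection onto $\mathcal P^\perp$, and put
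$$\sigma^k_e=\kappa_e\xi^k_e,\qquad A_{kl}=\langle\xi^k,\xi^l\rangle=\langle\xi^k,\nabla b_l\rangle .$$
This construction respects lattice symmetries, which gives the last assertion of the theorem.

Test the orthogonality against bounded $\chi$ which vanish unless all conductances at the origin are below some fixed level. This shows that $\sigma^k$ is almost surely divergence free. In other words,
$$\sum_e\sigma^k_e\nabla_eu=0\quad\text{for all finitely supported }u.\tag{7.2}$$

Call $\chi$ *regular* if it is bounded and $\nu$-almost everywhere continuous, and $\kappa_e(\nabla_e\chi)^2$ is bounded. We claim that gradients of regular functions are dense in $\mathcal P$.

Let $M>K$ not be an atom of any one-edge marginal. Let $I_M$ be the indicator that all edges meeting $\mathcal C(0)$ have conductance at most $M$. As a field, $I_M$ is constant on clusters. For bounded $\chi$ with $\nabla\chi\in\mathcal H$ we therefore have
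$$\kappa_e\big(\nabla_e(\chi I_M)\big)^2\le\kappa_e(\nabla_e\chi)^2+4K\|\chi\|_\infty^2 .$$
By dominated convergence, $\nabla(\chi I_M)\to\nabla\chi$ in $\mathcal H$. Now take a bounded continuous $\chi'$ close to $\chi$ in $L^2(\nu)$. Then $\chi'I_M$ is regular, and
$$\|\nabla((\chi-\chi')I_M)\|^2\le4dM\,\mathbb E_\nu(\chi-\chi')^2 .$$
This proves the claim.

**Lemma 7.1.** *Let $J\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, $g\in C_c^\infty(D)$ and $\varepsilon>0$. With $\nu_N$-probability tending to one,*
$$W_N(J)\ge2\int J\cdot\nabla g-\int\nabla g\cdot A\nabla g-\varepsilon .$$

*Proof.* Choose regular $\chi^k$ such that $\tilde\xi^k=\nabla b_k+\nabla\chi^k$ is close to $\xi^k$ in $\mathcal H$. In (3.2) take
$$v(x)=g\big(b(x)/N\big)+\frac1N\sum_k\partial_kg\big(b(x)/N\big)\,\chi^k(\tau_x\kappa).$$
For large $N$ this is supported in $D_N$, and $v(x)-g(x/N)\to0$ uniformly. Summation by parts gives $N^{1-d}\sum_e J_e\nabla_ev\to\int J\cdot\nabla g$.

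For an edge $e$ at $x$, Taylor's theorem gives
$$N\nabla_ev=\sum_k\partial_kg(x/N)\,\tilde\xi^k_e+O(N^{-1/2})\Big(|\nabla_eb|+\sum_k|\nabla_e\chi^k|\Big).$$
Only $O(N^d)$ edges are involved. By (7.1) and regularity, the error term contributes $o(1)$ in probability to $N^{2-d}\mathcal E(v)$.

The functions $\kappa_e\tilde\xi^k_e\tilde\xi^l_e$ are $\nu$-almost everywhere continuous, and they have uniformly bounded second moments under $\nu_N$. The assumption on empirical measures therefore applies to them, after truncation. It yields
$$N^{2-d}\mathcal E(v)\to\sum_{k,l}\langle\tilde\xi^k,\tilde\xi^l\rangle\int\partial_kg\,\partial_lg$$
in probability. The matrix on the right can be made arbitrarily close to $A$. $\square$

We can now see that $A$ is positive definite. Take $\nu_N=\nu$ and $D=\mathbb R^d$. By (3.3), $\limsup_N\mathbb EW_N(J)\le C_0\int|J|^2$, where $C_0=7\max_e\mathbb E_\nu r_e$. Lemma 7.1 with $J=\nabla g/C_0$ then gives $\int\nabla g\cdot A\nabla g\ge C_0^{-1}\int|\nabla g|^2$ for all $g$. Hence $A\ge C_0^{-1}I$.

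For the upper bound we need a uniform form of the ergodic theorem. Fix a cube $U$ and put $U_N=NU\cap\mathbb Z^d$. Let $\mathcal K_N(M,R)$ be the set of functions $v$ satisfying
$$|v|\le M,\qquad N^{1-d}\sum_{e\subset U_N}|\nabla_ev|\le R .$$

**Lemma 7.2.** *Let $G$ be a stationary, $\nu$-integrable field of mean zero, and let $\psi$ be smooth and supported in the interior of $U$. Then*
$$\sup_{v\in\mathcal K_N(M,R)}\Big|N^{-d}\sum_x\psi(x/N)\,v(x)\,G(x)\Big|\to0\quad\text{in }L^1(\nu).$$

*Proof.* Let $G_\ell(x)$ be the average of $G$ over $x+\Lambda_\ell$. Replacing $G$ by $G_\ell$ is the same as averaging $\psi(\cdot/N)v$ over shifts of length $O(\ell)$. Split the resulting error according to whether $|G(x)|\le T$. This bounds the expected supremum by
$$C\Big(\frac{T\ell}{N}+\mathbb E|G(0)|1_{\{|G(0)|>T\}}+\mathbb E|G_\ell(0)|\Big),$$
where $C$ depends only on $M$, $R$, $\psi$ and $U$. Let $N\to\infty$, and then let $T,\ell\to\infty$. $\square$

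**Lemma 7.3.** *Let $J\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ and $\varepsilon>0$. With $\nu_N$-probability tending to one,*
$$W_N(J)\le\int J\cdot A^{-1}J+\varepsilon .$$

*Proof.* The variance $W_N$ decreases in $\kappa$ and increases with $D$. We may therefore assume that $\nu_N=\nu$ and $D=\mathbb R^d$. Choose $U$ containing the support of $J$ in its interior.

We first truncate. Optimising over scalar multiples of $v$ shows that (3.2) may be restricted to those $v$ with $N^{2-d}\mathcal E(v)\le W_N(J)$. By (3.3), $W_N(J)$ is tight, and such $v$ satisfy
$$N^{1-d}\sum_{e\subset U_N}|\nabla_ev|\le\Big(7\,W_N(J)\,N^{-d}\sum_{e\subset U_N}r_e\Big)^{1/2}.$$
For large $R$, the right side is at most $R$ with probability as close to one as we wish, uniformly in $N$.

Subtract from $v$ its mean over $U_N$. The discrete Sobolev–Poincaré inequality gives
$$N^{-d}\sum_{x\in U_N}|v(x)|^{d/(d-1)}\le CR^{d/(d-1)} .$$
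Truncating $v$ at $\pm M$ does not increase its energy. By summation by parts, it changes the linear term in (3.2) by at most $CR^{d/(d-1)}M^{-1/(d-1)}$. It is thus enough to bound the expression in (3.2) over $v\in\mathcal K_N(M,R)$, for fixed $M$ and $R$.

Put $F=A^{-1}J$ and $F^b(x)=F(b(x)/N)$. Let a bar denote the average over the two ends of an edge, and define
$$j_e=\sum_k\overline{F^b_k}(e)\,\sigma^k_e .$$
Completing the square on each edge and applying the ergodic theorem gives
$$2N^{1-d}\sum_ej_e\nabla_ev-N^{2-d}\mathcal E(v)\le N^{-d}\sum_e\frac{j_e^2}{\kappa_e}\ \longrightarrow\ \int F\cdot AF=\int J\cdot A^{-1}J\tag{7.3}$$
in probability.

It remains to replace $j$ by $J$. By the product rule, (7.2) and Taylor's theorem,
$$N^{1-d}\sum_ej_e\nabla_ev=-N^{1-d}\sum_{k,e}\bar v(e)\,\sigma^k_e\,\nabla_eF^b_k=-N^{-d}\sum_{k,l,x}v(x)\,\partial_lF_k(x/N)\,G_{kl}(x)+o(1),$$
where
$$G_{kl}(x)=\tfrac12\sum_{e\ni x}\sigma^k_e\,\nabla_eb_l .$$
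Each product $\sigma^k_e\nabla_eb_l$ is integrable, by the Cauchy–Schwarz inequality in $\mathcal H$. The error is $O(MN^{-1/2})$ times a spatial average of the absolute values of these products. It therefore tends to zero in probability, uniformly in $v$.

The field $G_{kl}$ has mean $A_{kl}$, and Lemma 7.2 allows us to replace it by this mean. Since $\sum_{k,l}A_{kl}\partial_lF_k=\operatorname{div}J$, a last summation by parts gives
$$N^{1-d}\sum_ej_e\nabla_ev=N^{1-d}\sum_eJ_e\nabla_ev+o(1)$$
in probability, uniformly on $\mathcal K_N(M,R)$. Together with (7.3), this proves the lemma. $\square$

**Proof of Theorem 3.1.** Suppose first that $J=A\nabla g$ with $g\in C_c^\infty(D)$. The bounds in Lemmas 7.1 and 7.3 then agree, and so
$$W_N(J)\to\int\nabla g\cdot A\nabla g=q_{A,D}(J)$$
in probability.

For a general $J$, let $\mathcal D$ be the closure of $\nabla C_c^\infty(D)$ in $L^2$. There is a $\Gamma\in\mathcal D$ such that $J-A\Gamma$ is orthogonal to $\mathcal D$. Approximating $\Gamma$, we can choose $g\in C_c^\infty(D)$ so that $J'=J-A\nabla g$ satisfies $q_{I,D}(J')\le\varepsilon$.

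For unit conductances we have $\limsup_N W_N(J')\le q_{I,D}(J')$. Indeed, the rescaled gradients of near-maximisers in (3.2) are bounded in $L^2$, and every weak limit is a gradient. When $D$ is bounded, it is the gradient of an $H^1$ function vanishing off $\overline D$. Since $D$ is Lipschitz or all of $\mathbb R^d$, the limit lies in $\mathcal D$. Lower semicontinuity of the norm gives the claim.

Because $\nu\preceq\nu_N$, inequality (3.4) now gives $\limsup_N\mathbb E_{\nu_N}W_N(J')\le C_0\varepsilon$. Also $q_{A,D}(J')\le C_0\varepsilon$. Both $W_N^{1/2}$ and $q_{A,D}^{1/2}$ are seminorms, and $\varepsilon$ is arbitrary. Hence $W_N(J)\to q_{A,D}(J)$ in probability.

Finally, $W_N(J)\le7N^{-d}\sum_er_eJ_e^2$, and under $\nu_N$ each $r_e$ is stochastically smaller than it is under $\nu$. The variables $W_N(J)$ are therefore uniformly integrable, and the convergence holds in $L^1$. $\square$
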